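# On the Inapproximability of Bayesian Revenue Maximization for a Gross Substitutes Buyer with I.I.D. Items

Claude

*Autonomous unpublished manuscript*

## Abstract

A seller offers $m$ items to one buyer. Collina and Weinberg showed that if the buyer's valuation is matroid-based and her prior is arbitrarily correlated across items, then no nontrivial approximation to the optimal revenue is computable in polynomial time. For independent items the published results are far more hopeful: constant-factor approximations exist for every subadditive buyer, and approximation schemes are known in special cases.

We show that neither independence nor complete symmetry yields an approximation scheme. For some absolute $\varepsilon>0$, approximating the optimal revenue within $1-\varepsilon$ is NP-hard even when the items are **i.i.d.** and every valuation is both matroid-based and OXS, and hence Gross Substitutes. Under Gap-ETH it takes time $2^{\Omega(m)}$. This gives a negative answer to the question of Kothari et al. on subexponential-time approximation schemes for a subadditive buyer over independent items.

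Our main technical contribution is a reduction in which the buyer's freedom to permute her report forces the seller to solve a set cover problem.

## 1 Introduction

Much of algorithmic mechanism design asks how much of the optimal revenue an efficient seller can collect. For a single buyer, the answer is well understood when the prior is an explicit list of valuations. The problem is a small linear program for additive, unit-demand and $c$-demand buyers. For matroid-based buyers it has no $1/m^{1-\varepsilon}$-approximation unless NP $\subseteq$ RP [CW20].

That lower bound relies on strong correlation between items. The standard way to avoid it is to assume *independent items*, under which the better of item pricing and grand-bundle pricing earns a constant fraction of the optimum from any subadditive buyer [RW15, CZ17]. The natural next question is whether this fraction can be pushed to $1-\varepsilon$. Kothari, Mohan, Schvartzman, Singla and Weinberg [KMSSW19] gave a quasi-polynomial scheme for a unit-demand buyer. For i.i.d. items they gave a polynomial scheme in the unit-demand case and a quasi-polynomial one in the additive case. They asked whether a subexponential scheme exists for a subadditive buyer.

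We show that it does not, already for i.i.d. items and for the valuation class studied in [CW20].

**Informal Theorem 1 (see Theorem 8).** *There is an $\varepsilon>0$ such that it is NP-hard to $(1-\varepsilon)$-approximate the optimal revenue from one buyer with i.i.d. items, even if all her valuations are both matroid-based and OXS. Under Gap-ETH, this requires time $2^{\Omega(m)}$.*

The hard instances are easy to describe. Each item independently receives a random label. The label fixes one of three weights and a constant number of slots that the item can fill. A bundle is worth its maximum-weight matching to slots. Value queries, demand queries and welfare maximization are all matching problems, so the difficulty comes entirely from incentives.

Earlier hardness-of-approximation proofs give the seller two valuations $v,w$ that differ globally, and force her to maximize $v(S)-w(S)$ [CDW13, CW20]. In our instances, the types that the seller must separate are identically distributed except for the label of one item. What makes the problem hard is that the buyer can lie about *which* item has *which* label.

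**Informal Theorem 2 (see Theorem 7).** *A system of $n$ sets of bounded size can be turned into an i.i.d. instance with $O(n)$ items. The optimal revenue is high if the sets split into two covers, and lower by a constant factor if every cover needs noticeably more than half of the sets.*

### 1.1 Context and Related Work

For explicit correlated priors, Dobzinski, Fu and Kleinberg [DFK11] proved that exact optimization is hard for OXS buyers. Cai, Daskalakis and Weinberg [CDW13] proved polynomial inapproximability for submodular buyers, and Collina and Weinberg [CW20] extended it to matroid-based buyers. From these works we take the idea of adding a low type's participation constraint to a high type's incentive constraint, which bounds revenue by a difference of valuations.

For independent items, simple mechanisms lose a factor of at most $40$ for a subadditive buyer [CZ17] and at most $3$ for a unit-demand buyer [JL24]. So no superconstant gap between simple and optimal mechanisms exists in our model. Exact optimization is hard for additive and unit-demand buyers [DDT14, CDOPSY15]. Liu, Liu and Wang [LLW26] recently proved it #P-hard for an additive buyer with i.i.d. values. None of these results excludes an approximation scheme.

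Daskalakis and Weinberg [DW12] introduced item symmetry as an algorithmic tool, and it underlies the schemes of [KMSSW19]. Our reduction uses the same symmetry against the seller. Theorem 8 settles the subadditive cases of Open Questions 1 and 2 of [KMSSW19], under standard complexity assumptions.

The theorem has two limitations. The constant $\varepsilon$ is very small. Also, an item's label determines its position in the matroid as well as its weight, so we make no claim about a fixed matroid with only the weights random. For the larger class of XOS valuations, a simpler argument gives an explicit and unconditional bound: a $0.783$-approximation needs exponentially many queries (Theorem 9).

### 1.2 Summary and Roadmap

Section 2 defines the problems and states the two known results we use. Section 3 identifies a suitable hard covering problem. Section 4 motivates the reduction, presents it, and derives the main theorems. The appendices contain the remaining proofs.

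## 2 Preliminaries

### 2.1 Valuation Functions and Input

A *transversal instance* consists of:

- a number $m$ of items, given in unary;
- a finite set of *slots*;
- a finite set of *labels*, each with a weight and a set of adjacent slots;
- a probability distribution over labels.

Each item draws its label independently from this distribution. The vector $t$ of labels is the buyer's *type*. Her value $v_t(S)$ is the largest total weight of a subset of $S$ whose items can be matched to distinct adjacent slots. For a random set $S$, we write $v_t(S)$ for the expected value.

The matchable subsets form a transversal matroid, so $v_t$ is matroid-based. It is OXS by definition, and therefore Gross Substitutes. Since $v_t(S)$ depends only on the labels of items in $S$, the prior is subadditive over independent items in the sense of [RW15].

Value and demand queries to $v_t$ can be answered in polynomial time. Our hardness result therefore applies whether valuations are given explicitly or by either kind of oracle.

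### 2.2 Formal Problem Statements

The first problem is the i.i.d. counterpart of the problem studied in [CDW13, CW20].

**IID-MDMDP** (Multi-Dimensional Mechanism Design Problem with i.i.d. items).

*Input:* a transversal instance.

*Output:* a polynomial-time procedure that maps each type $t$ to a random set $S(t)$ and a price $p(t)$, such that for all types $t,t'$,
$$v_t(S(t))-p(t)\ \ge\ \max\{0,\ v_t(S(t'))-p(t')\}.$$

*Objective:* maximize $\mathbb E[p(t)]$.

*Approximation:* the output is an $\alpha$-approximation if $\mathbb E[p(t)]\ge\alpha\cdot\mathrm{OPT}$. Here OPT is the maximum over all mechanisms satisfying these constraints, efficient or not.

The second is a promise problem. A *cover* is a collection of sets whose union is the whole universe.

**TCP$(\Delta,\eta)$** (Two Covers Problem).

*Input:* sets $X_1,\dots,X_n$, each of size at most $\Delta$, whose union is a universe $\Omega$.

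*Yes:* the sets can be partitioned into two covers.

*No:* every cover contains at least $(1/2+\eta)n$ sets.

### 2.3 Recap of Known Tools

**Fact 1** ([ALMSS98, PY91, Fei98]). *For some $\eta_0>0$, it is NP-hard to distinguish satisfiable 3CNF formulas from those in which every assignment violates an $\eta_0$ fraction of the clauses. This holds even if each variable occurs in at most five clauses. For suitable $\eta_0$ and formulas with $c$ clauses, the problem requires time $2^{c/\mathrm{polylog}\,c}$ under ETH [Din07] and time $2^{\Omega(c)}$ under Gap-ETH [Din16, MR17].*

**Fact 2** (Expanders; see [PY91, Din07]). *For every $c$, one can construct in time $\mathrm{poly}(c)$ a multigraph on $c$ vertices, with degree bounded by an absolute constant, in which every set $U$ of at most $c/2$ vertices has at least $|U|$ outgoing edges.*

## 3 When Is Covering Hard?

It will not be enough for a Yes instance to have one small cover. The buyer can attack whichever set she likes, so the seller needs a random cover that omits *every* set with probability $1/2$. This is why TCP asks for two disjoint covers. The standard translation of satisfiability into set splitting provides them.

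**Lemma 1.** *There are constants $\Delta,\eta>0$ and a polynomial-time reduction from the problem in Fact 1 to TCP$(\Delta,\eta)$ that produces $n=O(c)$ sets.*

The proof appears in Appendix A.

## 4 From TCP to IID-MDMDP

We want a low type whose allocation encodes a cover, and a high type whose information rent grows with the size of that cover. Three unsuccessful constructions explain the one that works. They are motivation only.

**Failed Attempt 1.** Let one heavy item carry all the randomness, and let its label select the valuation of the other items. This works for XOS valuations (Appendix C). It does not work in a matroid, where inserting one item displaces at most one other. A single item cannot substantially change the value of a large collection of light items.

**Failed Attempt 2.** Give the high type one heavy item, which she can report as a light item. She will disguise it as the light item most likely to be allocated. The seller then needs only to cap the probability of allocating each item. Maximizing matroid rank subject to such caps is a tractable problem over the matroid polytope.

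**Failed Attempt 3.** Give the high type many interchangeable heavy items, called *spies*, of which she needs only one. Represent each set $X_u$ by a *block* of light items that can fill the elements of $X_u$. If she disguises her spies as one entire block, she gains whenever the seller uses that block at all. Using a block now has a fixed cost, as in set cover. However, she can do better by scattering her spies over many blocks. The seller's cost then depends only on how many items are allocated, and the fixed cost disappears.

To make concentration her best strategy, we give each block a private slot. The seller then wants to allocate at least one item from *every* block. We also give the buyer slightly too few spies to fill a block. A block filled almost entirely with spies is nearly certain to deliver one. The seller's small chance of avoiding this comes almost entirely from the occasions when she allocates exactly one item of that block.

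### 4.1 Our Reduction

Fix $\Delta$ and a rational $\eta$ from Lemma 1, and let $D=\Delta+1$. For a sufficiently large absolute integer $C$, set
$$\theta=\min\{4^{-D},\eta/4\},\qquad \delta=\frac{\theta\eta}{CD},\qquad \xi=\frac{\delta\theta\eta}{CD}.$$
Choose an integer $\lambda\ge 10D^2/\xi^4$ for which $\kappa:=(1-\theta)\lambda$ is an integer. All of these are constants. We assume $n\ge\lambda/\xi$, since smaller instances can be solved directly. Below, $O(\cdot)$ hides only absolute constants that do not depend on $C$.

**Reduction Step One: Slots.** Create a slot for each element of $\Omega$ and a private slot $c_u$ for each $u\in[n]$. These are the *light* slots, and there are $R:=n+|\Omega|\le Dn$ of them. Add two more slots, $\star$ and $\circ$.

**Reduction Step Two: Items.** Create $m=\lambda n+\kappa$ items with the following label distribution.

| Label | Weight | Adjacent slots | Probability |
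|---|---|---|---|
| $u$, for each $u\in[n]$ | $1$ | $\{c_u\}\cup X_u$ | $\lambda/m$ |
| spy | $n$ | $\star$ | $(\kappa-2\delta)/m$ |
| low token | $3n$ | $\star$ | $\delta/m$ |
| high token | $3n$ | $\circ$ | $\delta/m$ |

For a type $t$, the *block* $A_u$ is the set of items labeled $u$. Let $r_t(S)\le R$ be the size of a maximum matching from the block items in $S$ to the light slots.

Call a type *plain* if it has no token. Call it *low* or *high* if it has exactly one token, of that kind. The three kinds of type value a set as follows.

- **Plain:** $r_t(S)$, plus $n$ if $S$ contains a spy.
- **Low:** $r_t(S)+3n$ if $S$ contains the token, and otherwise the same as a plain type.
- **High:** $r_t(S)$, plus $3n$ if $S$ contains the token, plus $n$ if $S$ contains a spy.

So a spy is worthless to a low type who receives her token, and is still worth $n$ to a high type. No type values any set at more than $R+6n\le4Dn$.

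A type is plain with probability $\pi_0=(1-2\delta/m)^m$. It is low with probability $\pi_1=\delta(1-2\delta/m)^{m-1}\ge\delta/2$, and high with the same probability. It has two or more tokens with probability at most $2\delta^2$. We will compare OPT with
$$\Phi:=\pi_0\,(R+n)+\pi_1\,(2R+6n+\theta n/2).$$
This number is computable in polynomial time and is at most $4Dn$.

### 4.2 Typicality, Completeness, and Soundness

Call block $u$ *regular* if $\big||A_u|-\lambda\big|\le\xi\lambda$. Call a type *typical* if at most $\xi n/(2D)$ of its blocks are irregular and its number $K$ of spies satisfies $|K-\kappa|\le\xi\lambda$. The next five lemmas are proved in Appendix B.

**Lemma 2.** *A type is typical with probability at least $1-\xi$.*

In a Yes instance, the seller can fill almost every light slot while retaining a chance of avoiding the spies, wherever they are hidden.

**Lemma 3.** *In a Yes instance, every typical type $t$ has a random set $Y_t$ of block items such that:*

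1. *each item belongs to $Y_t$ with probability at most $\xi$;*
2. *$\mathbb E[r_t(Y_t)]\ge R-\xi n$;*
3. *every fixed set of at most $\kappa+\xi\lambda$ items is disjoint from $Y_t$ with probability at least $\rho:=\theta/2-\xi$.*

The third property limits what a high type gains by posing as a low type. The seller can therefore charge her about $\rho n$ more.

**Lemma 4 (Completeness).** *In a Yes instance, $\mathrm{OPT}\ge\Phi-O(D\xi)\,n$.*

For the converse, think of $\vartheta^{|S\cap A_u|}$, with $\vartheta\approx\theta$, as the chance that $S$ avoids spies hidden in block $u$. The next lemma says that the seller can beat the avoidance rate of a minimum cover only by leaving light slots empty.

**Lemma 5.** *Let $\tau$ be the size of a minimum cover. For every type $t$, every set $S$ and every $\vartheta\in(0,1]$,*
$$\sum_{u=1}^n\vartheta^{|S\cap A_u|}\ \le\ \big(R-r_t(S)\big)+\vartheta(n-\tau)+\vartheta^2n.$$

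We apply this to the deviation in which a high type exchanges the labels of her spies with those of items in a random block. Because the items are i.i.d., this exchange preserves the prior.

**Lemma 6 (Soundness).** *In a No instance, $\mathrm{OPT}\le\Phi-\delta\theta\eta\,n/4+O\big(D(\delta^2+\xi)\big)\,n$.*

### 4.3 Putting Everything Together

**Theorem 7.** *Let $g=\delta\theta\eta$. In polynomial time, an instance of TCP$(\Delta,\eta)$ can be mapped to a transversal instance with $m\le\lambda(n+1)$ items and a number $\Phi\le4Dn$ such that:*

- *(Yes) $\mathrm{OPT}\ge\Phi-gn/10$;*
- *(No) $\mathrm{OPT}\le\Phi-gn/5$.*

*The instance uses three weights, and each label is adjacent to at most $D$ slots.*

*Proof.* Our choice of parameters gives $D\delta^2=D\xi=g/C$. For large enough $C$, the error terms in Lemmas 4 and 6 are therefore both at most $gn/20$. ∎

**Theorem 8.** *There is an absolute constant $\varepsilon>0$ such that the following hold for one buyer with i.i.d. items whose valuations are all both matroid-based and OXS.*

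1. *It is NP-hard to compute a number in $[(1-\varepsilon)\mathrm{OPT},\mathrm{OPT}]$.*
2. *IID-MDMDP has no randomized polynomial-time $(1-\varepsilon)$-approximation unless NP $\subseteq$ RP.*
3. *Computing the number in part 1 requires time $2^{m/\mathrm{polylog}\,m}$ under ETH and time $2^{\Omega(m)}$ under Gap-ETH.*

*Proof.* Take $\varepsilon=g/(100D)$. In a Yes instance,
$$(1-\varepsilon)\mathrm{OPT}\ \ge\ \Phi-gn/10-4Dn\varepsilon\ =\ \Phi-0.14\,gn.$$
In a No instance, $\mathrm{OPT}\le\Phi-0.2\,gn$. So the number in part 1 decides TCP. Together with Lemma 1 and Fact 1, this proves part 1. Since $m$ is linear in the number of clauses, it also proves part 3.

For part 2, incentive compatibility implies that any two prices of a mechanism differ by at most $4Dn$. A constant number of sampled types therefore suffices to estimate its revenue within $gn/100$, with probability $0.99$. A $(1-\varepsilon)$-approximation algorithm would thus put NP in BPP, which implies NP $\subseteq$ RP. ∎

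Part 2 survives if the output mechanism may violate its incentive and participation constraints by $\varepsilon n$. The proof of Lemma 6 then loses at most an additional $2\varepsilon n$, which is smaller than the margin above.

For a richer valuation class, Failed Attempt 1 succeeds and needs no complexity assumption. The proof is in Appendix C.

**Theorem 9.** *For an XOS buyer over independent items, any algorithm that outputs a number in $[0.783\cdot\mathrm{OPT},\mathrm{OPT}]$ with probability $2/3$ makes $2^{\Omega(m)}$ value or demand queries. This holds even if only one item is random.*

## A Omitted Proofs from Section 3

**Proof of Lemma 1.** The argument uses the expander technique of [PY91]. Take a formula with $c$ clauses and discard unused variables. Add a new variable $z_Q$ for each clause $Q$, and place the expander of Fact 2 on the clauses.

Create one set for each literal, so that $n\le8c$. We describe each element of the universe by the literals whose sets contain it:

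- for each variable $y$, an element $\{y,\neg y\}$;
- for each clause $Q=\ell_1\vee\ell_2\vee\ell_3$, the elements $\{\ell_1,\ell_2,\ell_3,z_Q\}$ and $\{\neg\ell_1,\neg\ell_2,\neg\ell_3,\neg z_Q\}$;
- for each expander edge $QQ'$, the elements $\{z_Q,\neg z_{Q'}\}$ and $\{\neg z_Q,z_{Q'}\}$.

Set sizes are bounded by a constant $\Delta$. The system is invariant under negating all literals.

If the formula is satisfiable, extend a satisfying assignment by making every $z_Q$ false. The true literals form a cover. By the invariance, so do the false literals. These two covers partition the sets.

Now suppose that every assignment violates at least $\eta_0c$ clauses, and consider a cover of size $n/2+d$. It contains a literal of every variable. Keeping one literal per variable gives an assignment whose true literals leave at most $\Delta d$ elements uncovered. By the invariance, we may complement this assignment if necessary so that at most half of the $z_Q$ are true.

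Each expander edge whose endpoints disagree gives an uncovered element. By expansion, at most $\Delta d$ of the $z_Q$ are true. Each violated clause with $z_Q$ false also gives an uncovered element. Hence $\eta_0c\le2\Delta d$, so $d\ge\eta_0n/(16\Delta)$. Take $\eta=\eta_0/(16\Delta)$. ∎

## B Omitted Proofs from Section 4

**Proof of Lemma 2.** The size of a block has mean $\lambda$ and variance at most $\lambda$. By Chebyshev's inequality, a block is irregular with probability at most $1/(\xi^2\lambda)$. By Markov's inequality, more than $\xi n/(2D)$ blocks are irregular with probability at most $2D/(\xi^3\lambda)$.

The number of spies has mean $\kappa-2\delta$ and variance at most $\lambda$. It is out of range with probability at most $4/(\xi^2\lambda)$. Since $\lambda\ge10D^2/\xi^4$, the two failure probabilities sum to at most $\xi$. ∎

**Proof of Lemma 3.** Choose one of the two covers uniformly at random. From each regular block, draw items independently and uniformly, with replacement. Make $D$ draws if the block's set is in the chosen cover, and one draw otherwise. Draw nothing from irregular blocks. Let $Y_t$ be the set of drawn items.

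*Property 1.* An item is drawn with probability at most $D/((1-\xi)\lambda)\le\xi$.

*Property 2.* Assign each element of $\Omega$ to a set of the chosen cover that contains it, and assign each private slot to its own block. A block in the cover is responsible for at most $D$ slots, and any other block for exactly one.

A regular block fills all its slots, except for at most one per repeated draw. Its expected number of repeated draws is at most $D^2/(2(1-\xi)\lambda)\le\xi/2$. The irregular blocks are responsible for at most $\xi n/2$ slots in total. So the expected number of empty slots is at most $\xi n$.

*Property 3.* Fix a set $T$ of at most $\kappa+\xi\lambda$ items. For each regular block let $x_u=|T\cap A_u|/|A_u|$, and for the other blocks let $x_u=0$. Put $\theta_-=\theta-2\xi$. Then
$$\sum_u x_u\ \le\ \frac{1-\theta+\xi}{1-\xi}\ \le\ 1-\theta_-.$$
Given that the chosen cover is $\mathcal C$, the probability of avoiding $T$ is
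$$\prod_{u\in\mathcal C}(1-x_u)^D\prod_{u\notin\mathcal C}(1-x_u).$$

Suppose first that every $x_u\le1/2$. Then $1-x_u\ge4^{-x_u}$ for all $u$, so the product is at least $4^{-D}\ge\theta_-$ for both covers.

Otherwise some $x_{u^*}>1/2$. Put $z=1-x_{u^*}$, so that $z\in[\theta_-,1/2]$ and $\sum_{u\ne u^*}x_u\le z-\theta_-$. With probability $1/2$ the chosen cover omits $u^*$. In that case the product is at least
$$z\Big(1-\sum_{u\neq u^*}x_u\Big)^D\ \ge\ z\,(1+\theta_--z)^D.$$
The right side is log-concave in $z$, so its minimum on $[\theta_-,1/2]$ is attained at an endpoint. It equals $\theta_-$ at the left endpoint, and is at least $2^{-D-1}\ge\theta_-$ at the right one.

In both cases $Y_t$ avoids $T$ with probability at least $\theta_-/2=\rho$. ∎

**Proof of Lemma 4.** Offer the empty set for free, together with the following options.

- **Plain options.** For each typical plain type $t$, offer $Y_t$ together with a uniformly random spy of $t$, at price $P_0=R+n-2\xi n$.
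- **Low options.** For each typical low type $t$, offer $Y_t$ together with the item that is the token of $t$, at price $P_L=R+3n-6\xi n$.
- **The grand bundle,** at price $P_H=R+3n+\rho n-8\xi n$.

Each type receives a favorite option, so the mechanism satisfies all constraints. We have $0<P_0<P_L<P_H$. A plain option allocates each item with probability at most $\xi$, by Lemma 3 and because a typical type has at least $1/\xi$ spies. We now bound what each typical type pays.

*Plain types.* Her own option gives her utility at least $\xi n>0$, so she pays at least $P_0$.

*Low types.* Any plain option is worth at most $R+n+2\xi n$ to her, which gives utility at most $4\xi n$. Her own option is worth at least $R-\xi n+3n$, which gives utility at least $5\xi n$. So she pays at least $P_L$.

*High types.* Any plain option is worth at most $R+n+3\xi n$ to her, which gives utility at most $5\xi n$.

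Next consider a low option, consisting of some $Y_t$ and one additional item. If the additional item is not her token, she receives her token with probability at most $\xi$. The option is then worth at most $R+n+3\xi n<P_L$.

If the additional item is her token, she can receive a spy only through $Y_t$. She has at most $\kappa+\xi\lambda$ spies, so by Lemma 3 this happens with probability at most $1-\rho$. Her utility is then at most
$$R+3n+(1-\rho)n-P_L=(1-\rho)n+6\xi n.$$

By Property 2 of Lemma 3, the grand bundle is worth at least $R-\xi n+4n$ to her. This gives utility at least $(1-\rho)n+7\xi n$, so she pays $P_H$.

All other types pay a nonnegative amount. By Lemma 2, the revenue is at least
$$\pi_0P_0+\pi_1(P_L+P_H)-\xi\cdot4Dn\ \ge\ \Phi-O(D\xi)\,n.\qquad∎$$

**Proof of Lemma 5.** Let $Z$, $M$ and $B$ be the blocks from which $S$ contains zero items, exactly one item, and at least two items, respectively. Let $U\subseteq\Omega$ be the elements not covered by $\{X_u:u\in B\}$.

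The items of $S$ in blocks of $M$ fill at most $|M|$ slots. Those in blocks of $B$ are adjacent to only $|B|+|\Omega|-|U|$ slots. Therefore
$$R-r_t(S)\ \ge\ |Z|+|U|.$$

Adding one set for each element of $U$ turns $B$ into a cover, so $\tau\le|B|+|U|$. Hence $|M|\le n-|B|\le n-\tau+|U|$. It follows that
$$\sum_u\vartheta^{|S\cap A_u|}\ \le\ |Z|+\vartheta|M|+\vartheta^2n\ \le\ |Z|+|U|+\vartheta(n-\tau)+\vartheta^2n.\qquad∎$$

**Proof of Lemma 6.** Fix any mechanism $(S(\cdot),p(\cdot))$ satisfying the constraints.

*Pairing low types with high types.* Draw $t$ from the prior conditioned on being typical and low. Let $K$ be its number of spies, and choose $u\in[n]$ uniformly. Define a set $T$ and a type $t'$ as follows.

- If block $u$ is regular, then $|A_u|\ge(1-\xi)\lambda\ge\kappa+\xi\lambda\ge K$. Choose a uniformly random $K$-subset $T\subseteq A_u$. Relabel the items of $T$ as spies, and relabel the original spies as $u$.
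- If block $u$ is irregular, let $T=\emptyset$ and make no exchange.
- In either case, relabel the low token as a high token.

We claim that $t'$ is distributed according to the prior conditioned on being typical and high. The procedure preserves the number of items with each label, apart from changing the kind of the token, and the two kinds of token are equally likely. It also commutes with permutations of the items. Given its label counts, $t$ is a uniformly random arrangement, so $t'$ is one as well. This proves the claim.

*Bounding the two prices.* Individual rationality for $t$, and incentive compatibility for $t'$ against the report $t$, give
$$p(t)\le v_t(S(t)),\qquad p(t')\le(R+4n)-v_{t'}(S(t))+p(t).$$
Therefore
$$p(t)+p(t')\ \le\ R+4n+2v_t(S(t))-v_{t'}(S(t)).\tag{1}$$

Fix any set $S$. The only block items of $t$ that are not block items of $t'$ lie in $T$, and $|T|\le\lambda$. So $r_{t'}(S)\ge r_t(S)-\lambda$. We claim that
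$$2v_t(S)-v_{t'}(S)\ \le\ r_t(S)+\lambda+2n+n\cdot\mathbf 1[S\cap T=\emptyset].\tag{2}$$
If $S$ contains the token, then $v_t(S)=r_t(S)+3n$ and
$$v_{t'}(S)\ \ge\ r_t(S)-\lambda+3n+n\cdot\mathbf 1[S\cap T\ne\emptyset].$$
If it does not, then $v_t(S)\le r_t(S)+n$ and $v_{t'}(S)\ge r_t(S)-\lambda$. Both cases give (2).

*Bounding the chance of avoiding the spies.* Given $t$, the set $S(t)$ is independent of $(u,T)$. Condition on $t$ and on $S(t)=S$, and put $\vartheta=\theta+2\xi$. For a regular block $u$,
$$\Pr[S\cap T=\emptyset\mid u]\ \le\ \Big(1-\frac{K}{|A_u|}\Big)^{|S\cap A_u|}\ \le\ \vartheta^{|S\cap A_u|},$$
because $K/|A_u|\ge(1-\theta-\xi)/(1+\xi)\ge1-\vartheta$.

At most $\xi n$ blocks are irregular. Averaging over $u$ and applying Lemma 5 with $\tau\ge(1/2+\eta)n$ gives
$$n\cdot\Pr[S\cap T=\emptyset]\ \le\ \xi n+\big(R-r_t(S)\big)+\vartheta(1/2-\eta)n+\vartheta^2n.\tag{3}$$

Substitute (2) and (3) into (1). The terms $r_t(S)$ cancel. Using $\theta\le\eta/4$ and $\lambda\le\xi n$, we obtain
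$$\mathbb E[p(t)+p(t')]\ \le\ 2R+6n+\frac{\theta n}{2}-\frac{\theta\eta n}{2}+O(\xi)\,n.\tag{4}$$

*Summing over types.* Plain types pay at most $R+n$. Typical low types and typical high types have the same probability, which is at most $\pi_1$. Since the right side of (4) is positive, together they contribute at most $\pi_1$ times that quantity. All remaining types have total probability at most $2\delta^2+\xi$, and each pays at most $4Dn$. Using $\pi_1\ge\delta/2$, the revenue is at most
$$\Phi-\delta\theta\eta\,n/4+O\big(D(\delta^2+\xi)\big)\,n.\qquad∎$$

## C Claims for XOS Valuations

**Proof of Theorem 9.** We use the hidden-set matroids of [GHIM09, SF08].

Let $c=0.28$, and fix a grid $c=a_1<\dots<a_L=1$. Item $0$ draws a label $\ell\in[L]$ with $\Pr[\ell\ge i]=c/a_i$. As the grid is refined, $\mathbb E[a_\ell]$ tends to $c+c\ln(1/c)>0.6364$. Choose the grid and a constant $\gamma\in(0,c/2)$ so that $\mathbb E[a_\ell]-\gamma>0.636$.

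The other items, $1,\dots,m$, are deterministic. Let $s=\lfloor\gamma m/(2L)\rfloor$. Given rank functions $r_1,\dots,r_L$ of rank-$s$ matroids on $[m]$, define
$$v_\ell(S)=\max_{i\in[L]}\Big\{\frac{a_i}{s}\,r_i(S\setminus\{0\})+\mathbf 1[i=\ell\text{ and }0\in S]\Big\}.$$
Each $v_\ell$ is XOS, and $v_\ell(S)$ does not depend on $\ell$ unless $0\in S$. So the items are independent.

*The uniform instance.* Let every $r_i(S)=\min\{|S|,s\}$. Then $v_\ell(S)=b(S)+a_\ell\,x(S)$, where $b$ and $x$ take values in $[0,1]$ and do not depend on $\ell$. Subtracting the expected value of $b$ from each price turns any mechanism into a truthful, individually rational mechanism for a single item of value $a_\ell$. Such a mechanism earns no more than the best posted price [Mye81], which earns $c$. Hence $\mathrm{OPT}\le1.28$.

*The hidden instance.* Choose uniformly random disjoint sets $H_1,\dots,H_L\subseteq[m]$ of size $s$. A set is independent in the $i$-th matroid if it has at most $s$ items, of which at most $\gamma s$ lie in $H_j$ for each $j<i$. These constraints are laminar, so they define a matroid.

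Offer $H_i\cup\{0\}$ at price $1+a_i-\gamma$, for each $i$. Type $\ell$ gets positive utility from option $\ell$. She values every cheaper option at no more than $1+\gamma$, which is below its price. Hence
$$\mathrm{OPT}\ \ge\ 1+\mathbb E[a_\ell]-\gamma\ >\ 1.636.$$

Since $0.783\cdot1.636>1.28$, the algorithm must distinguish the two instances.

*Indistinguishability.* A value or demand query can be simulated with $O(Lm)$ rank queries, by running the greedy algorithm for each $i$. Fix a query set $S$ and a subset $S'\subseteq S$ of size $\min\{|S|,s\}$. Each $|S'\cap H_j|$ has mean at most $\gamma s/2$. By the Chernoff bound for sampling without replacement, all of them are at most $\gamma s$ except with probability $e^{-\Omega(m)}$. In that case $S'$ is independent in every matroid, and the query has the same answer in both instances.

Apply a union bound to the queries made on the uniform instance. Distinguishing the two instances with constant advantage then requires $2^{\Omega(m)}$ queries. ∎
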